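\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\IG}{\mathrm{IG}}

\title[Local limit theorem for edge-reinforced random walk]
{Return probabilities and the local limit theorem for edge-reinforced random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study linearly edge-reinforced random walk on $\Z^d$, $d\ge3$, with initial
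weights $a\ge A/d$, where $A$ is an absolute constant. We prove that the return
probability decays with exponent $\min\{d/2,(2d-1)a\}$, and that the local limit
theorem holds if and only if $a>d/(4d-2)$. This gives the local limit theorem at
weak reinforcement in every dimension $d\ge3$. In high dimensions it locates a
transition inside the transient phase, below which the walk obeys the central
limit theorem but returns to the origin anomalously often.

\medskip\noindent
\textit{\textbf{Keywords}}: Reinforced random walk, Local limit theorem,
Heat kernel, Random conductances, Traps.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper determines how fast the transition probabilities of edge-reinforced
random walk decay, and when they are asymptotically Gaussian. Two behaviors
occur, one standard and one anomalous, and we find the initial weight that
separates them.

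The edge-reinforced random walk (ERRW) on $\Z^d$ with initial weight $a>0$
starts at $X_0=0$ and moves to a neighbor $y$ of $X_n$ with probability
\[
\bP(X_{n+1}=y\mid X_0,\dots,X_n)
=\frac{a+N_n(X_n,y)}{\sum_{z\sim X_n}(a+N_n(X_n,z))}.
\]
Here $N_n(x,y)$ counts the crossings of the undirected edge $\{x,y\}$ up to
time $n$. The model was introduced by Coppersmith and Diaconis in 1986, and
Pemantle \cite{Pe} found its phase transition on trees. On $\Z^d$, recurrence for
small $a$ was proved by Sabot and Tarr\`es \cite{ST} and by Angel, Crawford and
Kozma \cite{ACK}. Transience for large $a$ and $d\ge3$ is due to Disertori, Sabot
and Tarr\`es \cite{DST}. Poudevigne \cite{Po} showed that the transition is
unique. Sabot and Zeng \cite{SZ} represented the transient walk through a
stationary field, and deduced a functional central limit theorem for
sufficiently large $a$. Tails of the first return time are studied in \cite{FR},
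where the upper bound in higher dimensions concerns small $a$.

To our knowledge, neither the local version of the central limit theorem nor the
decay exponent of $\bP(X_{2n}=0)$ in the transient phase was known. The ERRW is
a mixture of reversible walks, and such walks can be diffusive and still have
anomalous heat kernels. This was shown for the annealed kernel by Fontes and
Mathieu \cite{FM}, and for the quenched kernel by Berger, Biskup, Hoffman and
Kozma \cite{BBHK}. The general local limit theorems for ergodic conductances
\cite{ADS,AT} assume negative moments of order larger than $d/2$. They may well
apply to the ERRW when $a$ is very large. But the edge weights that enter its
environment have negative moments only of order less than $a$, and the
threshold found below is close to $a=1/4$.

Throughout the paper,
\[
\kappa=(2d-1)a .
\]
Our first result is proved in Section~\ref{s:an}.

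\begin{theorem}\label{t:1}
There is an absolute constant $A$ such that the following holds for all $d\ge3$,
$a\ge A/d$ and $n\ge1$.
\begin{enumerate}
\item If $\kappa\le d/2$, then for every $\epsilon>0$,
\[
c\,n^{-\kappa}\le \bP(X_{2n}=0)\le\sup_x\bP(X_{2n}=x)
\le C_\epsilon\, n^{-\kappa+\epsilon}.
\]
\item If $\kappa>d/2$, then $\sup_x\bP(X_n=x)\le Cn^{-d/2}$.
\end{enumerate}
\end{theorem}

The second result, proved in Section~\ref{s:st}, is the local limit theorem. Let
$\mu(x)$ be the total conductance at $x$ in the stationary environment of
Section~\ref{s:env}, and put
\[
\Phi(x)=\frac{\E[\mu(0)^{1/2}\mu(x)]}{\E[\mu(0)^{1/2}]\,\E[\mu(0)]},
\qquad
k_n(x)=\frac{e^{-|x|^2/(2\sigma^2n)}}{(2\pi\sigma^2n)^{d/2}} .
\]
We write $x\equiv n$ if $x_1+\dots+x_d$ and $n$ have the same parity.

\begin{theorem}\label{t:2}
Let $d\ge3$ and $a\ge A/d$. Then $X_n/\sqrt n$ converges in law to
$\mathcal N(0,\sigma^2I)$ for some $\sigma>0$, the function $\Phi$ is positive
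and bounded, and $\Phi(x)\to1$ as $|x|\to\infty$. Moreover,
\begin{equation}\label{llt}
\lim_{n\to\infty}\ \sup_{x\equiv n}\ n^{d/2}\,
\bigl|\bP(X_n=x)-2\Phi(x)k_n(x)\bigr|=0
\end{equation}
holds if and only if $a>d/(4d-2)$, that is, $\kappa>d/2$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Together, the theorems give
\[
\lim_{n\to\infty}\frac{\log\bP(X_{2n}=0)}{\log n}=-\min\{d/2,\ (2d-1)a\}.
\]
\item For $d\ge4A$ the threshold $d/(4d-2)$ is larger than $A/d$, so both
regimes occur. In low dimensions our assumption allows only the standard regime.
We do not compute $A$, and we do not treat transient weights $a<A/d$.
\end{enumerate}
\end{remark}

The letters $c,C$ denote positive constants that may depend on $d$, $a$ and
fixed auxiliary parameters. We write $\PP$, $\E$ and $\|\cdot\|_p$ for
probability, expectation and $L^p$ norm over the environment. The walk in a fixed
environment has law $P_x$ and transition matrix $P$. Finally,
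$B(x,\rho)=x+[-\rho,\rho]^d$ and $B_\rho=B(0,\rho)$.

\section{Moments of the environment}\label{s:env}

In this section we bound the probability that the environment contains a deep
trap. We first recall how the environment is built.

Let $G$ be a finite connected graph with positive edge weights $W_e$ and a
distinguished vertex $\delta$. Parallel edges are allowed and loops are
discarded. The \emph{field} of $G$ is $\psi=e^\phi$, where $\phi_\delta=0$ and
$(\phi_x)_{x\neq\delta}$ has the probability density
\begin{equation}\label{dens}
\exp\Bigl\{-\sum_{e=\{x,y\}}W_e\bigl(\cosh(\phi_x-\phi_y)-1\bigr)\Bigr\}
\Bigl(\sum_{\mathcal T}\prod_{e=\{x,y\}\in\mathcal T}W_ee^{\phi_x+\phi_y}\Bigr)^{1/2}
\prod_{x\ne\delta}\frac{e^{-\phi_x}}{\sqrt{2\pi}} .
\end{equation}
The sum is over spanning trees. For $e=\{x,y\}$ put
\[
c_e=W_e\psi(x)\psi(y),\qquad \mu(x)=\sum_{e\ni x}c_e,\qquad
\beta_x=\mu(x)/\psi(x)^2 .
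\]
(This $\beta$ is twice the potential of \cite{STZ,SZ}.) In particular,
\begin{equation}\label{ratio}
W_{xy}\psi(y)\le\beta_x\psi(x).
\end{equation}
We use four known facts.

\smallskip\noindent\textbf{(F1)} \cite{ST}. If the $W_e$ are i.i.d.\
Gamma$(a,1)$, the ERRW on $G$ started at $o$ has law $\E[\psi(o)P_o(\cdot)]$,
where $P_o$ is the law of the walk among the conductances $c_e$. Indeed,
multiplying \eqref{dens} by $\psi(o)$ moves the distinguished vertex to $o$.

\smallskip\noindent\textbf{(F2)} \cite{STZ,SZ}. Fix the weights and a set
$U\not\ni\delta$. For distinct $x,y\in U\cup\{\delta\}$ let
\[
W^U_{xy}=\sum_\gamma\ \prod_{e\in\gamma}W_e\prod_{z\text{ inner}}\beta_z^{-1},
\]
where $\gamma$ runs over the paths from $x$ to $y$ with no inner vertex in
$U\cup\{\delta\}$, and factors are counted with multiplicity. Given $\beta$
outside $U\cup\{\delta\}$, the restriction of $\psi$ to $U$ is the field of the
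weights $W^U$. The law of $\beta$ on a set $S\not\ni\delta$ depends only on the
weights inside $S$ and on the total weight from each vertex of $S$ to the
complement. Restrictions of $\beta$ to disjoint sets that are not joined by an
edge are independent.

\smallskip\noindent\textbf{(F3)} \cite[Theorem 6]{Po}. For a convex $f\ge0$ and
coefficients $\lambda_x\ge0$, the expectation $\E f(\sum_x\lambda_x\psi(x))$
does not increase when the weights are increased. The same holds when two
vertices are identified. To see this, let the weight between them tend to
infinity in \eqref{dens}.

\smallskip\noindent\textbf{(F4)} \cite{SZ}. Give the edges of $\Z^d$ i.i.d.\
Gamma$(a,1)$ weights. For a cube $\Lambda$, let $\psi_\Lambda$ be the field of the
graph in which all vertices outside $\Lambda$ are identified with $\delta$. These
fields can be coupled so that they have a common potential $\beta$. The pair
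$(W,\beta)$ is stationary and finitely dependent. As $\Lambda\uparrow\Z^d$,
$\psi_\Lambda$ converges a.s.\ to a translation-equivariant function $\psi$ of
$(W,\beta)$. Either $\psi\equiv0$ a.s., or $\psi>0$ everywhere a.s.

\smallskip
Let $\IG(w)$ be the inverse Gaussian law with mean $1$ and variance $1/w$. For
$\xi\sim\IG(w)$ and fixed $s>0$,
\begin{equation}\label{ig}
\E\xi^{-s}=\E\xi^{1+s}\asymp1+w^{-s}.
\end{equation}
This law arises in two ways. First, attach a leaf to a vertex $y$ by an edge of
weight $w$. By \eqref{dens} the old field keeps its law, and its value at the
leaf is $\psi(y)\xi$ with an independent $\xi\sim\IG(w)$. So (F3) also compares
$G$ with any connected subgraph that contains $\delta$ and the support of
$\lambda$.

Second, define
\[
\eta(U)=\sum_{x\in U}W^U_{x\delta},\qquad
\bar\psi_U=\eta(U)^{-1}\sum_{x\in U}W^U_{x\delta}\,\psi(x).
\]
Then, given $\beta$ outside $U\cup\{\delta\}$,
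\begin{equation}\label{bar}
\bar\psi_U\sim\IG(\eta(U)).
\end{equation}
Indeed, in the density \eqref{dens} for $W^U$, multiply the weights at $\delta$ by
$\lambda$ and add $\log\lambda$ to every $\phi_x$, $x\in U$. The total mass is
still one, so
$\E e^{-(\lambda^2-1)\eta\bar\psi_U/2}=e^{-(\lambda-1)\eta}$ with $\eta=\eta(U)$.
This is the required Laplace transform. Note also that, by (F2), identifying the
vertices of $U$ with one another does not change the law of $\eta(U)$.

Our first lemma bounds the variance of the field by the energy of a flow.

\begin{lemma}\label{l:flow}
Orient the edges of $G$ without directed cycles, so that $\delta$ is the only
vertex with no outgoing edge. Write $e^+$ for the head of $e$. Let $m(y)$ be the
value of $\E\psi(y)^2$ in the subgraph formed by the oriented paths from $y$. If
$\theta$ is a unit flow from $o$ to $\delta$ that respects the orientation, then
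\[
m(o)\le1+\sum_e\theta_e^2\,m(e^+)/W_e .
\]
\end{lemma}

\begin{proof}
We may assume that $G$ is the subgraph formed by the paths from $o$. Let $x$ be a
vertex with no incoming edge, and let $G'$ be $G$ without $x$. Take coefficients
$\lambda\ge0$ and a probability vector $(p_e)$ on the edges leaving $x$. Cut $x$
into one leaf for each such edge, and give the leaf of $e$ the coefficient
$\lambda_xp_e$. By (F3) and the description of leaves,
\[
\E_G(\lambda\cdot\psi)^2\le\E_{G'}(\lambda'\cdot\psi)^2
+\sum_{e\text{ leaving }x}(\lambda_xp_e)^2\,\E_{G'}\psi(e^+)^2/W_e .
\]
Here $\lambda'$ is obtained by moving the mass $\lambda_xp_e$ to $e^+$. By (F3)
again, $\E_{G'}\psi(e^+)^2\le m(e^+)$. Start with $\lambda=\one_o$ and remove the
vertices one at a time, with $p_e$ proportional to $\theta_e$. Then
$\lambda_xp_e=\theta_e$ at each stage, and at the end all the mass is at
$\delta$.
\end{proof}

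We return to $\Z^d$ and set
\[
\alpha=\min\{\kappa+\tfrac12,\ d\}.
\]
Say that $(M_q)$ holds if there is an integer $R\ge1$ such that, for every
edge $e$, viewed as a set of two vertices,
\[
\limsup_{\Lambda\uparrow\Z^d}\E\,\eta_\Lambda(e)^{-s}<\infty
\quad(0<s<2\alpha-1),\qquad
\limsup_{\Lambda\uparrow\Z^d}\E\,\eta_\Lambda(B_R)^{-q}<\infty .
\]

\begin{proposition}\label{p:M}
\begin{enumerate}
\item If $a\ge5\lceil\max\{q,2d\}\rceil$ and $d\ge3$, then $(M_q)$ holds.
\item There are absolute constants $d_0,A_0$ such that $(M_q)$ holds for every
$q$ when $d\ge d_0$ and $a\ge A_0/d$.
\end{enumerate}
\end{proposition}

\begin{proof}
All bounds below are uniform in the cube $\Lambda$, provided that it contains the
fixed sets and paths involved.

\emph{Step 1: parallel connections.} Consider $k$ edge-disjoint subgraphs, each
joining a vertex of $U$ to $\delta$. Take separate copies of them, and glue the
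copies only at these $k$ vertices and at $\delta$. By (F2), the value of $\eta$ at
the glued vertex is $\eta_1+\dots+\eta_k$, where the $\eta_i$ are the values in
the separate subgraphs and are independent. Applying (F3) with $f(x)=x^{-s}$,
together with \eqref{ig} and \eqref{bar}, gives
\begin{equation}\label{par}
\E\eta(U)^{-s}\le C+C\,\E\Bigl(\sum_i\eta_i\Bigr)^{-s}
\le C+C\prod_{i=1}^k\E\eta_i^{-s/k}.
\end{equation}

\emph{Step 2: proof of (1).} Suppose first that $a\ge5$, and keep only an
oriented orthant $\N^3$. A P\'olya urn with three colors defines a random oriented
path that is uniform on each level. Its flow has energy at most
$\sum_{n\ge0}\binom{n+2}2^{-1}=2$. In Lemma~\ref{l:flow}, $W_e$ is independent of
$m(e^+)$, and $\E W_e^{-1}\le1/4$. Induction from the boundary of $\Lambda$ gives
$\E m(y)\le1+2\cdot2/4=2$ for every $y$. Thus $\E\psi_\Lambda(0)^2\le2$, and
$\E\eta_\Lambda(\{0\})^{-1}\le1$ by \eqref{bar}.

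If $a\ge5k$, split each edge into $k$ parallel edges with independent
Gamma$(a/k,1)$ weights. Then \eqref{par} bounds $\E\eta(U)^{-k}$ for every finite
$U\ni0$. This proves (1).

\emph{Step 3: high dimensions.} Put $b=d-3$ and $p=\PP(W_e\ge1)$. Since
$p\ge c\min\{a,1\}$ with an absolute constant $c$, we can make $bp$ as large as
we like by choosing $d_0$ and $A_0$. We claim that in $\Z^b$, for some $c_0>0$,
\begin{equation}\label{pos}
\PP\bigl(\eta_\Lambda(\{0\})\ge c_0\bigr)\ge c_0 .
\end{equation}
Call an edge open if $W_e\ge1$. Choose $n$ so that every oriented path of length
$n$ from $0$ ends outside $\Lambda$. Define
\[
Z=(bp)^{-n}\sum_\gamma1,\qquad
Z_2=(bp)^{-2n}\sum_{\gamma,\gamma'}2^{|\gamma\cap\gamma'|},
\]
where the sums are over such paths that are open, and $|\gamma\cap\gamma'|$
counts common edges. Then $\E Z=1$. Two independent uniform oriented paths share
an edge with probability at most $C/b$, with $C$ absolute for $b\ge4$ \cite{CD}.
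By the Markov property,
\[
\E Z_2\le\sum_{j\ge0}\bigl(2C/(bp)\bigr)^j\le2 .
\]

Suppose that $Z>0$. Keep only the open paths and identify their endpoints with
$\delta$. The uniform measure on these paths is Markovian. Let $\theta$ be its
flow, and let $\tilde m(y)$ be the mean of $2^{|\gamma\cap\gamma'|}$ for two
independent such paths from $y$. Writing $2^j=1+\sum_{i<j}2^i$ gives
$\tilde m(0)=1+\sum_e\theta_e^2\tilde m(e^+)$, and likewise from every other
vertex. Lemma~\ref{l:flow} and induction yield $m(0)\le\tilde m(0)=Z_2/Z^2$.

A positive variable $\xi$ of mean one satisfies
$\E[\xi/(1+\xi)]\ge1/(1+\E\xi^2)$, by Cauchy--Schwarz. So (F3) with
$f(x)=1/(1+x)$, and Cauchy--Schwarz once more, give
\[
\E\frac{\psi_\Lambda(0)}{1+\psi_\Lambda(0)}
\ge\E\Bigl[\frac{Z^2}{2Z_2};Z>0\Bigr]\ge\frac{(\E Z)^2}{2\E Z_2}\ge\frac14 .
\]
Since $\IG(w)$ concentrates at $0$ as $w\to0$, \eqref{pos} follows from
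\eqref{bar}.

\emph{Step 4: one hyperplane.} We show that in $\Z^{d-1}=\Z^2\times\Z^b$,
\begin{equation}\label{hyp}
\E\psi_\Lambda(0)^{-s}\le C_s\qquad(0<s<a).
\end{equation}
Keep only the edges of the sheet $\Z^2\times\{0\}$ and of the fibers
$\{j\}\times\Z^b$. Apply (F2), with $U$ the part of the sheet in $\Lambda$. Each
fiber is replaced by one edge from $j$ to $\delta$. The weights $\eta_j$ of these
edges are independent of one another and of the weights of the sheet.

Let $J$ be the graph distance from $0$ to the nearest $j$ that lies outside
$\Lambda$ or has $\eta_j\ge c_0$. By \eqref{pos},
$\PP(J>\ell)\le(1-c_0)^{\ell^2}$. Given the $\eta_j$, keep only a shortest path
to this $j$, together with its edge to $\delta$ if $j\in\Lambda$. On this graph
$\psi(0)$ is a product of independent inverse Gaussian variables. Since
$\E W_e^{-s}<\infty$, \eqref{ig} and (F3) give
$\E\psi_\Lambda(0)^{-s}\le\E C^{J+1}<\infty$.

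\emph{Step 5: proof of (2).} Suppose that $k$ edge-disjoint paths leave $U$ and
eventually follow distinct lines in the direction $+e_1$. Choose a large integer
$M$, stop the $i$th path in the hyperplane $\{x_1=M+i\}$, and add all edges of
that hyperplane. The $k$ subgraphs obtained are edge-disjoint. By \eqref{hyp} and
the description of leaves, each has $\E\eta_i^{-s}\le C_s$ for $s<a$. By
\eqref{par}, $\E\eta(U)^{-s}\le C_s$ for $s<ka$.

For $U=B_R$, straight lines give $k=(2R+1)^{d-1}$, and we choose $R$ with $ka>q$.
For $U=\{0,e_1\}$ use the following initial segments, each continued in the
direction $+e_1$:
\begin{itemize}
\item the edge from $e_1$ to $2e_1$;
\item the edges from $e_1$ to $e_1\pm e_i$, $i\ge2$;
\item the segments from $0$ to $\pm2e_i$, $i\ge2$;
\item the edge from $0$ to $-e_1$, followed by the segment to $-e_1+3e_2$.
\end{itemize}
This gives $k=4d-2$, and $ka=2\kappa\ge2\alpha-1$.
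\end{proof}

From now on we assume $\alpha>2$ and $(M_q)$, where $q$ is large in terms of $d$,
$\alpha$ and finitely many auxiliary exponents. For $d\ge d_0$ and $a\ge A_0/d$
this is no restriction, after enlarging $d_0$ and $A_0$ if necessary. For
$3\le d<d_0$ we take $a$ so large that $\alpha=d$. The auxiliary exponents can
then be chosen in terms of $d$ alone, and Proposition~\ref{p:M}(1) applies once
$a$ is large enough. These finitely many conditions determine the constant $A$.

Let $c_e$ and $\mu$ be defined on $\Z^d$ from the limit $\psi$ in (F4), and let
$D(x)=\sum_{n\ge0}P^n(x,x)$. Given $K\ge1$, call $x$ \emph{good} if $W_e\ge1/K$
for every edge of $B(x,R)$.

\begin{lemma}\label{l:mom}
Almost surely $\psi>0$, and:
\begin{enumerate}
\item $\mu(0)$ and $D(0)$ belong to $L^p$ for every $p<\alpha$;
\item on the event that $0$ is good, $\mu(0)$, $1/\mu(0)$ and $1/c_e$, $e\ni0$,
belong to $L^{q/3}$;
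\item the ERRW on $\Z^d$ has law
\begin{equation}\label{rep}
\bP(\cdot)=\E\bigl[\mu(0)^{1/2}P_0(\cdot)\bigr]\big/\,\E\bigl[\mu(0)^{1/2}\bigr].
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We work in a large cube $\Lambda$ and then pass to the limit.

We begin with a change of variables that underlies the derivation of the mixing
measure in \cite{ST}. Multiply \eqref{dens} by the Gamma densities of the weights,
and replace $W_e$ by $c_e$. Since
$W_e\cosh(\phi_x-\phi_y)=\frac12c_e(e^{-2\phi_x}+e^{-2\phi_y})$, the joint
density of $(c,\phi)$ is a function of $c$ times
\[
\prod_{x\in\Lambda}\exp\bigl\{-(2da+1)\phi_x-\tfrac12\mu(x)e^{-2\phi_x}\bigr\}.
\]
So the variables $\beta_x/2$, $x\in\Lambda$, are i.i.d.\ Gamma$(da+\frac12,1)$ and
independent of $c$. In particular they have all positive moments.

(2) If $0$ is good, \eqref{ratio} shows that all ratios of values of $\psi$ in
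$B_R$ are at most $\prod_{z\in B_R}(1+K\beta_z)$. The variable $\bar\psi_{B_R}$ is a
convex combination of these values. By \eqref{ig}, \eqref{bar} and $(M_q)$, it and
its inverse are bounded in $L^q$. H\"older's inequality and Fatou's lemma give
(2). In particular $\psi(0)>0$ with positive probability, so $\psi>0$ a.s.\ by
(F4).

(1) Let $e=\{x,y\}$, $\eta=\eta(e)$ and $\bar\psi=\bar\psi_e$. By \eqref{ratio},
\[
c_e\le(\beta_x+\beta_y)\min\{\psi(x),\psi(y)\}^2\le(\beta_x+\beta_y)\bar\psi^{\,2}.
\]
Write $\mathcal R(S)$ for the effective resistance from $S$ to $\delta$. The
transition probabilities are $W_{zw}\psi(w)/(\beta_z\psi(z))$, so the factors
$\psi$ telescope along a path. Summing over the paths that escape from $e$ gives
$\mathcal R(e)^{-1}=\sum_{z\in e}\psi(z)W^e_{z\delta}=\eta\bar\psi$.

Choose the edge $e$ at $x$ with the largest conductance. Since
$\mathcal R(x)\le1/c_e+\mathcal R(e)$, the expected number of visits to $x$
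before leaving $\Lambda$ is
\[
D_\Lambda(x)=\mu(x)\mathcal R(x)\le2d\bigl(1+(\beta_x+\beta_y)\bar\psi/\eta\bigr).
\]
For $p>1$, \eqref{ig} and \eqref{bar} bound both $\E\bar\psi^{\,2p}$ and
$\E(\bar\psi/\eta)^p$ by $C(1+\E\eta^{1-2p})$. This is bounded when $p<\alpha$.
Sum over the $2d$ possible edges and use H\"older's inequality. The probability
of a closed path is a product of factors $W/\beta$, so
$D_\Lambda(x)\uparrow D(x)$. Hence (1) follows.

(3) We have $\psi(0)=\mu(0)^{1/2}\beta_0^{-1/2}$, with $\beta_0$ independent of
$c$. Thus (F1) gives \eqref{rep} in $\Lambda$, for events determined by paths that
stay in $\Lambda$. The bound just proved makes $\mu(0)^{1/2}$ uniformly
integrable, so the identity passes to the limit.
\end{proof}

\section{Anomalous decay of the return probability}\label{s:an}

We prove Theorem~\ref{t:1} in this section. The anomalous term comes from a trap
consisting of one edge at the origin. For the upper bound we watch the walk only
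on a cluster of good sites, as in \cite{BBHK,BKM}. We show that this trace has
standard heat-kernel decay, and then estimate the time lost in the holes of the
cluster.

Goodness is a finitely dependent property whose probability tends to one as
$K\to\infty$. Fix $K$ large. By \cite{LSS} and the standard estimates for highly
supercritical percolation (see \cite{AP}), the good sites have a unique infinite
cluster $\GG$. Let $\HH(x)$ be the component of $x$ in $\Z^d\setminus\GG$, empty
if $x\in\GG$. Let $\hat x$ be the point of $\GG$ nearest to $x$, with ties broken
lexicographically. The same estimates give stationary radii $N(x)\ge1$, with all
moments finite, such that $B(x,N(x))$ contains:
\begin{itemize}
\item the holes $\HH(y)$, for $y=x$ and $y\sim x$, and their outer boundaries;
\item a path in $\GG$ from $\hat x$ to $\hat y$, for each $y\sim x$.
\end{itemize}

Extend a function $f$ on $\GG$ to $\Z^d$ by $F(x)=f(\hat x)$. Summing along these
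paths gives, for $1\le s\le2$,
\begin{equation}\label{ext}
\sum_{e}|\nabla F(e)|^s\le C\sum_{e\subset\GG}\Gamma(e)|\nabla f(e)|^s,
\qquad \Gamma(e)=\sum_{x:\,e\subset B(x,N(x))}N(x)^d .
\end{equation}
The weights $\Gamma(e)$ have all moments. By Lemma~\ref{l:mom}(1), the variable
\[
\Theta(x)=\sum_{z\in B(x,N(x))}D(z)
\]
belongs to $L^p$ for every $p<\alpha$. From any starting point, the number of
visits to $z$ is dominated by a geometric variable of mean $D(z)$. Hence, in a
fixed environment, the total time spent in $B(x,N(x))$ has $L^p$ norm at most
$C_p\Theta(x)$. In particular, if
\[
H_n(x)=\sup_yP_y\bigl(X\text{ spends at least $n/4$ steps in }\HH(x)\bigr),
\]
then
\begin{equation}\label{H}
\E H_n(x)\le C_pn^{-p}\qquad(p<\alpha).
\end{equation}

Let $\tilde X$ be the walk $X$ with independent exponential holding times of mean
one. Let $T_t$ be the time at which $\tilde X$ has spent time $t$ in $\GG$, and put
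$Y_t=\tilde X_{T_t}$. The chain $Y$ is reversible with respect to $\mu$ on $\GG$.
Its Dirichlet form is at least
\[
\EE_\GG(f)=\sum_{e\subset\GG}c_e\,\nabla f(e)^2 .
\]
Write $h_t(x,y)=P_x(Y_t=y)/\mu(y)$. Let $\Q$ be the probability measure with density
proportional to $\mu(0)\one_{\{0\in\GG\}}$. Under $\Q\otimes P_0$, the environment
seen from $Y$ is stationary and reversible. By Lemma~\ref{l:mom}(2) and
H\"older's inequality, we can pass between $\Q$ and $\PP(\cdot\mid0\in\GG)$ at the
price of an arbitrarily small loss in the exponent of an $L^p$ norm.

\begin{lemma}\label{l:h}
For every $m\ge1$, if $q$ is large enough,
$\|h_t(0,0)\|_{L^m(\Q)}\le C(1+t)^{-d/2}$.
\end{lemma}

\begin{proof}
For $t\le1$ use $h_t(0,0)\le1/\mu(0)$. Suppose $t\ge1$. Fix
$d<\nu<d+1/m$ and put $\ell=2\nu/(\nu-2)$. Choose $s\in(1,2)$ such that
$s^*=ds/(d-s)>\ell$. Let $f$ be supported in $\GG\cap B_\rho$, $\rho\ge1$. The Sobolev
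inequality $\|F\|_{s^*}\le C\|\nabla F\|_s$ on $\Z^d$, \eqref{ext}, and H\"older's
inequality on each side give
\[
\Bigl(\sum_{x\in\GG}\mu(x)|f(x)|^{\ell}\Bigr)^{2/\ell}
\le S_\rho\,\rho^{2-2d/\nu}\,\EE_\GG(f).
\]
Here $S_\rho$ is a product of fixed powers of averages over $B_{\rho+1}$ of fixed
powers of $\mu(x)\one_{\{x\in\GG\}}$ and
$\Gamma(e)^{2/s}c_e^{-1}\one_{\{e\subset\GG\}}$. By Jensen's inequality and
Lemma~\ref{l:mom}(2), any prescribed moment of $S_\rho$ is bounded uniformly in
$\rho$, once $q$ is large.

A Sobolev inequality implies a heat-kernel bound \cite[Section 2.4]{Da}. So the
kernel $h^\rho$ of $Y$ killed outside $B_\rho$ satisfies
\begin{equation}\label{kill}
\sup_{x,y}h^\rho_t(x,y)\le CS_\rho^{\nu/2}\rho^{\nu-d}t^{-\nu/2}.
\end{equation}

Let $\tau_\rho$ be the exit time of $Y$ from $B_\rho$. The jumps of $Y$ are
square integrable under $\Q\otimes P_0$, because a jump from $y$ stays in
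$B(y,N(y))$. The forward--backward martingale decomposition \cite{LZ} and
Doob's inequality give
\[
\Q\otimes P_0(\tau_\rho\le t)\le Ct/\rho^2 .
\]
By time reversal, the closed paths of duration $t$ that leave $B_\rho$ have at
most twice the mass of those that leave it before time $t/2$. Hence
\[
h^{2\rho}_t(0,0)-h^\rho_t(0,0)\le2P_0(\tau_\rho\le t/2)\,
\sup_{x,y}h^{2\rho}_{t/2}(x,y).
\]
Take $\rho=2^j\sqrt t$, apply Cauchy--Schwarz and \eqref{kill}, and sum over
$j\ge0$. We obtain
\[
\|h_t(0,0)\|_{L^m(\Q)}\le Ct^{-d/2}\sum_{j\ge0}2^{j(\nu-d-1/m)}\le Ct^{-d/2}.
\qedhere
\]
\end{proof}

Next we restore the time spent in the holes. Put
\[
u_n(x,y)=P^n(x,y)/\mu(y),\qquad
U_n(x)=\max_{z\in\GG\cap B(x,N(x))}u_{2\lfloor n/4\rfloor}(z,z).
\]

\begin{lemma}\label{l:U}
For every $r\ge1$ and $\epsilon>0$, if $q$ is large enough,
\[
\|U_n(0)\|_r\le C\bigl(n^{-d/2}+n^{-1-\alpha/r+\epsilon}\bigr).
\]
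\end{lemma}

\begin{proof}
Let $1\le p<\alpha$. During a unit of its own time, $Y$ attempts a Poisson number
of jumps, independent of its discrete skeleton. An attempt from $y$ adds at most
one excursion of $\tilde X$ into a hole, whose duration has $L^p(P_y)$ norm at most
$C\Theta(y)$. By stationarity and Minkowski's inequality,
\begin{equation}\label{T}
\|T_v\|_{L^p(\Q\otimes P_0)}\le C(1+v).
\end{equation}

Let $\tilde u$ be the density of $\tilde X$ with respect to $\mu$, and suppose
that $0\in\GG$. Since $\tilde u_t(0,0)$ decreases in $t$,
\[
t\,\tilde u_{2t}(0,0)\le\frac1{\mu(0)}\int_0^\infty P_0(Y_v=0,\ T_v\ge t)\,dv .
\]
The part $v>t$ is at most $\int_t^\infty h_v(0,0)\,dv$. For $v\le t$, one of the
two halves of the trajectory of $Y$ must take real time at least $t/2$. Time
reversal and the Markov property give
\[
\frac{P_0(Y_v=0,\ T_v\ge t)}{\mu(0)}
\le2E_0\bigl[\one_{\{T_{v/2}\ge t/2\}}\,h_{v/2}(Y_{v/2},0)\bigr].
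\]
Now $h_v(y,0)^2\le h_v(y,y)h_v(0,0)$. By stationarity and Lemma~\ref{l:h}, the
last factor has $L^m(\Q\otimes P_0)$ norm at most $C(1+v)^{-d/2}$. Take $m>r$ and
put $\vartheta=p(1/r-1/m)$. H\"older's inequality and \eqref{T} yield, for
$t\ge2$,
\begin{align*}
\|\tilde u_{2t}(0,0)\|_{L^r(\Q)}
&\le Ct^{-d/2}+\frac Ct\int_0^t
\Bigl(\frac{1+v}t\Bigr)^{\vartheta}(1+v)^{-d/2}\,dv\\
&\le Ct^{-d/2}+Ct^{-1-\vartheta}\log t .
\end{align*}
The exponent $\vartheta$ can be taken arbitrarily close to $\alpha/r$.

The graph is bipartite, so the spectral measure of $P$ at $0$ is symmetric. Since
$\lambda\le e^{\lambda-1}$, it follows that $u_{2n}(0,0)\le2\tilde u_{2n}(0,0)$.
Finally, apply the estimate with an exponent slightly larger than $r$ and pass
from $\Q$ to $\PP$. For $r'>r$, H\"older's inequality and stationarity give
\[
\|U_n(0)\|_r\le\bigl\|u_{2\lfloor n/4\rfloor}(0,0)\one_{\{0\in\GG\}}\bigr\|_{r'}
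\sum_z\PP\bigl(N(0)\ge|z|_\infty\bigr)^{1/r-1/r'},
\]
and the sum is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}]
The probability that the ERRW spends its first $2n$ steps on a given edge at the
origin is
\begin{equation}\label{trap}
\prod_{j=0}^{2n-1}\frac{a+j}{2da+j}\ge c\,n^{-\kappa}.
\end{equation}
This is the lower bound.

For the upper bound we claim that
\begin{equation}\label{dec}
P^n(0,x)\le H_n(0)+H_n(x)+\mu(x)\sqrt{U_n(0)U_n(x)} .
\end{equation}
The first two terms cover the paths that avoid $\GG$ during the first or the last
quarter of the time. Decompose every other path at its first and last visits to
$\GG$, and reverse the final piece. With $\tau$ the hitting time of $\GG$, these
paths have total probability
\[
\mu(x)\sum_{i,j\le n/4}\sum_{z,z'}P_0(\tau=i,X_\tau=z)\,P_x(\tau=j,X_\tau=z')\,
u_{n-i-j}(z,z').
\]
As $P$ is a contraction of $\ell^2(\mu)$, Cauchy--Schwarz gives
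\begin{equation}\label{cs}
u_l(z,z')^2\le u_{2k}(z,z)\,u_{2k}(z',z')\qquad(l\ge2k).
\end{equation}
Since $n-i-j\ge n/2$, this proves \eqref{dec}.

We insert \eqref{dec} in \eqref{rep}. The weight $\mu(0)^{1/2}$ has all moments of
order less than $2\alpha$, and $H_n\le1$. By \eqref{H} and H\"older's inequality,
\begin{equation}\label{e1}
\E\bigl[\mu(0)^{1/2}(H_n(0)+H_n(x))\bigr]\le Cn^{-\alpha+1/2+\epsilon}.
\end{equation}
The product $\mu(0)^{1/2}\mu(x)$ has all moments of order less than $2\alpha/3$,
uniformly in $x$. Apply Lemma~\ref{l:U} with $1/r$ slightly smaller than
$1-3/(2\alpha)$. For some $p>1$ we get
\begin{equation}\label{e2}
\bigl\|\mu(0)^{1/2}\mu(x)\sqrt{U_n(0)U_n(x)}\bigr\|_p
\le C\bigl(n^{-d/2}+n^{-\alpha+1/2+\epsilon}\bigr).
\end{equation}
Since $\alpha-\frac12=\min\{\kappa,d-\frac12\}$, both upper bounds follow.
\end{proof}

\section{Standard decay and the local limit theorem}\label{s:st}

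We now prove Theorem~\ref{t:2}. The central limit theorem and an energy estimate
give convergence of the heat kernel in probability. The bounds of
Section~\ref{s:an} then allow us to take expectations.

The conductances are stationary and ergodic, and $\bar\mu=\E\mu(0)$ is finite. By
De Masi, Ferrari, Goldstein and Wick \cite{DFGW}, the law of $X_n/\sqrt n$ under
$P_0$ converges weakly, in $\PP$-probability, to a centered Gaussian law. By
lattice symmetry its covariance is $\sigma^2I$. It is given by
\[
\sigma^2=\bar\mu^{-1}\inf_\chi\ \E\sum_{y\sim0}c_{0y}\bigl(f(y)-f(0)\bigr)^2,
\qquad f(x)=x_1+\chi(x),
\]
where $\chi$ runs over bounded stationary functions of the environment.

To see that $\sigma>0$, put $F(x)=f(\hat x)$. Since $F(x)-x_1$ is stationary and
integrable, $\E[F(e_1)-F(0)]=1$. Sum along the path from $\hat0$ to
$\widehat{e_1}$, and use stationarity and Cauchy--Schwarz. This gives
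\[
1\le C\,\E\Bigl[\sum_{e\ni0,\ e\subset\GG}\Gamma(e)^2/c_e\Bigr]\;
\E\sum_{y\sim0}c_{0y}\bigl(f(y)-f(0)\bigr)^2 .
\]
The first expectation is finite, so $\sigma>0$.

\begin{lemma}\label{l:llt}
If $\alpha>d/2$, then for every $\epsilon>0$,
\[
\lim_{n\to\infty}\sup_{x\equiv n}
\PP\Bigl(n^{d/2}\bigl|u_n(0,x)-2k_n(x)/\bar\mu\bigr|>\epsilon\Bigr)=0 .
\]
\end{lemma}

\begin{proof}
We write $O_\PP$ and $o_\PP$ for bounds that hold in $\PP$-probability. Use
\eqref{dec} with $x=0$, \eqref{H}, and Lemma~\ref{l:U} with $1/r$ slightly smaller
than $1-1/\alpha$. They show that
\begin{equation}\label{ui}
n^{d/2}P^{2n}(0,0)\ \text{is uniformly integrable}.
\end{equation}
In particular $u_{2n}(0,0)=O_\PP(n^{-d/2})$. Put
\[
v_n(y)=\tfrac12\bigl(u_n(0,y)+u_{n+1}(0,y)\bigr),\qquad
\EE(f)=\sum_ec_e\nabla f(e)^2 .
\]
By the spectral theorem,
\begin{equation}\label{en}
\EE(v_n)\le\tfrac12\bigl(u_{2n}(0,0)-u_{2n+2}(0,0)\bigr)
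\le\frac Cn\,u_{2\lfloor n/2\rfloor}(0,0)=O_\PP(n^{-d/2-1}).
\end{equation}

\emph{Step 1: convergence in $\ell^1(\mu)$.} Fix large $L,M$ and a small
$\zeta>0$. Let $w=n^{d/2}v_n$, $f=\min\{w,M\}$ and $F(y)=f(\hat y)$. Then
$\EE(f)=O_\PP(n^{d/2-1})$. Divide $B=B_{L\sqrt n}$ into cubes of side about
$\zeta\sqrt n$, and let $\bar F$ equal the average of $F$ on each of them.

With probability tending to one, the paths used in \eqref{ext} for the edges of
$B$ lie in $B_{2L\sqrt n}$. So Cauchy--Schwarz gives
$\sum_{e\subset B}|\nabla F(e)|=O_\PP(n^{(d-1)/2})$. By the $\ell^1$ Poincar\'e
inequality on the small cubes,
\[
\sum_{y\in B}|F(y)-\bar F(y)|\le\zeta\,O_\PP(n^{d/2}),
\]
where the last factor does not depend on $\zeta$.

Next consider the sites $y$ that are joined to $\hat y$ by a path of at most $J$
edges, all of conductance at least $1/J$. Over these sites,
$\sum|f(y)-F(y)|^2\le C_J\EE(f)=o_\PP(n^{d/2})$. The density of the other sites
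tends to zero as $J\to\infty$. Since $|f-\bar F|\le M$ and $\mu(0)$ is
integrable, we conclude that
\[
n^{-d/2}\sum_{y\in B}\mu(y)|f(y)-\bar F(y)|\longrightarrow0
\]
in probability, as $n\to\infty$ and then $\zeta\to0$. The truncation costs
\[
n^{-d/2}\sum_y\mu(y)(w-f)(y)\le M^{-1}n^{d/2}u_{2n}(0,0)=M^{-1}O_\PP(1).
\]

Thus $v_n$ is close in $\ell^1(\mu)$ on $B$ to a function that is constant on each
small cube. It is therefore close to its own $\mu$-average on each cube. The
central limit theorem gives the mass of $\mu v_n$ on such a cube, and the ergodic
theorem g\kern0pt ives the mass of $\mu$. The masses of $\mu v_n$ and $\mu k_n$
outside $B$ are small when $L$ is large. Letting $n\to\infty$, then $\zeta\to0$,
then $M,L\to\infty$, we obtain
\begin{equation}\label{l1}
\sum_y\mu(y)\bigl|v_n(y)-k_n(y)/\bar\mu\bigr|=o_\PP(1).
\end{equation}

\emph{Step 2: convergence in $\ell^2(\mu)$.} Let
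\[
S=\bigl\{y:\ u_{2\lfloor n/2\rfloor}(y,y)>Mn^{-d/2}\bigr\}.
\]
Then $\PP(0\in S)\to0$ as $M\to\infty$, uniformly in $n$. For $j\in\{n,n+1\}$,
stationarity and the symmetry of $u_j$ give
\[
\E\Bigl[\mu(0)\sum_{y\in S}\mu(y)u_j(0,y)^2\Bigr]=\E\bigl[P^{2j}(0,0);\ 0\in S\bigr].
\]
By \eqref{ui}, $n^{d/2}$ times this quantity tends to zero as $M\to\infty$,
uniformly in $n$. If $0\notin S$, then \eqref{cs} shows that
$\{v_n>Mn^{-d/2}\}\subset S$. For large $M$ we also have
$|v_n-k_n/\bar\mu|\le v_n$ on this set. Off this set,
$|v_n-k_n/\bar\mu|\le(M+C)n^{-d/2}$, and we use \eqref{l1}. Hence
\begin{equation}\label{l2}
\sum_y\mu(y)\bigl(v_n(y)-k_n(y)/\bar\mu\bigr)^2=o_\PP(n^{-d/2}).
\end{equation}

\emph{Step 3: pointwise convergence.} Let $x\equiv n$, $j=\lfloor n/2\rfloor$ and
$l=n-j$. Since $u_{n+1}(0,x)=0$,
\[
u_n(0,x)=2\sum_y\mu(y)v_j(y)u_l(y,x).
\]
Replace $v_j$ by $k_j/\bar\mu$. By Cauchy--Schwarz and \eqref{l2}, the error is
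$o_\PP(n^{-d/4})\,u_{2l}(x,x)^{1/2}$. By stationarity this is $o_\PP(n^{-d/2})$,
uniformly in $x$.

The remaining term is $2E_xk_j(X_l)/\bar\mu$, which has the same law as
$2E_0k_j(x+X_l)/\bar\mu$. The functions $z\mapsto n^{d/2}k_j(x+z\sqrt l\,)$ are
uniformly bounded and uniformly Lipschitz. By the central limit theorem this term
equals $2k_n(x)/\bar\mu+o_\PP(n^{-d/2})$, uniformly in $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}]
The central limit theorem under $\bP$ follows from \eqref{rep} and dominated
convergence. The variables $\mu(0)^{1/2}\mu(x)$ are bounded in $L^p$ for some
$p>1$, so $\Phi$ is bounded. By (F4) the environment is a factor of a finitely
dependent field, hence mixing. Therefore $\Phi(x)\to1$.

Suppose that $\kappa>d/2$. By \eqref{rep},
\[
\bP(X_n=x)-2\Phi(x)k_n(x)
=\frac{\E\bigl[\mu(0)^{1/2}\mu(x)\bigl(u_n(0,x)-2k_n(x)/\bar\mu\bigr)\bigr]}
{\E[\mu(0)^{1/2}]} .
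\]
Multiply the integrand by $n^{d/2}$. By Lemma~\ref{l:llt} it then tends to zero in
probability, uniformly over $x\equiv n$. By \eqref{dec}, \eqref{e1} and \eqref{e2},
it is dominated by the sum of a family that tends to zero in $L^1$ and a family
that is bounded in $L^p$, $p>1$, both uniformly in $x$. This proves \eqref{llt}.

If $\kappa<d/2$, then \eqref{trap} gives $n^{d/2}\bP(X_{2n}=0)\to\infty$, so
\eqref{llt} fails.

Finally, let $\kappa=d/2$. Lemma~\ref{l:llt} still applies, because
$\alpha=(d+1)/2$. Let $I_n$ be the event in \eqref{trap}. In almost every
environment, $P_0(I_n)$ decays exponentially. Fatou's lemma and \eqref{rep} give
\[
\liminf_{n\to\infty}\frac{\bP(X_{2n}=0,\ I_n^c)}{2\Phi(0)k_{2n}(0)}\ge1 .
\]
On the other hand, $I_n\subset\{X_{2n}=0\}$ and $\bP(I_n)\ge cn^{-d/2}$. So
\eqref{llt} fails at $x=0$.
\end{proof}

\end{document}
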